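\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Top}{\operatorname{Top}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Hilb}{\operatorname{Hilb}}

\begin{document}
\title{Number of moduli for plane curves with a prescribed Tjurina number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any topological class of germs of reduced complex plane curves, we determine all the Tjurina numbers that occur, and the number of moduli of the curves having each of them. These Tjurina numbers form an interval. For a branch, we give the largest one in closed form.
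\end{abstract}

\maketitle

\section*{Introduction}

Zariski \cite{Za} asked how many parameters are needed to describe the analytic types in the topological class $\Top(S)$ of a germ of plane curve $S$. Normal forms for these types are now available \cite{HH,HR}. The number of parameters of the \emph{generic} curve was computed by Genzmer for branches in \cite{G1}, for unions of smooth curves in \cite{G2}, and for all curves in \cite{G3}. This is equivalent to computing the smallest Tjurina number $\tau_{\min}$ of the class; see \cite{AABM,GH1} for branches.

Much less is known about the other curves of the class. The stratification by the Tjurina number was studied for $x^a+y^b$ in \cite{BGM,LaP}. Some classes on which $\tau$ is constant were found in \cite{LuP,AH,AlH}, and \cite{AH} contains an upper bound for $\tau$ on a class of branches. In this article, we extend the computation of \cite{G2,G3} from the generic stratum to all the strata.

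For $C\in\Top(S)$, let $\Sigma_C$ be the base of the semiuniversal equisingular deformation of $C$. In the germ $\{\tau=\tau(C)\}\subset\Sigma_C$, each analytic type occurs on a discrete set \cite{Te}. We call \emph{number of moduli with Tjurina number $k$} the largest dimension $\mathcal M_k(S)$ of these germs, for $C\in\Top(S)$ with $\tau(C)=k$. The number computed in \cite{G2,G3} is $\mathcal M_{\tau_{\min}}(S)$.

In Section \ref{sec:comb}, we attach to the dual graph of the minimal desingularization a finite set of \emph{admissible types} $w$, some of them called \emph{extremal}, and three explicit integers $\rho(w)$, $z(w)$, $h(w)$. Let $\mu$ be the Milnor number, and let $m_i+2$ be the multiplicity of the reduced total transform of $S$ at the $i$-th centre of blowing-up.

\begin{mainthm}\label{thmA}
Let $S$ be any singular germ of reduced curve in $(\C^2,0)$.
\begin{enumerate}
\item Every $C\in\Top(S)$ with $\tau(C)>\tau_{\min}$ has arbitrarily small equisingular deformations with Tjurina number exactly $\tau(C)-1$. In particular, the Tjurina numbers of $\Top(S)$ are all the integers of an interval $[\tau_{\min},\tau_{\max}]$.
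\item Its ends are
\[
\tau_{\min}=\mu-\max_{w\ \mathrm{admissible}}\rho(w),\qquad
\tau_{\max}=\mu-\min_{w\ \mathrm{extremal}}\rho(w).
\]
\item For every integer $k=\mu-r$ of this interval,
\[
\mathcal M_k(S)=\sum_i\frac{m_i(m_i-1)}2+r-\min_w\bigl(h(w)+2\rho(w)\bigr),
\]
where $w$ runs over the admissible types with $\rho(w)-z(w)\le r\le\rho(w)$.
\end{enumerate}
\end{mainthm}

\begin{mainthm}\label{thmB}
Let $S$ be a singular branch whose semigroup has minimal generators $\bar\beta_0<\dots<\bar\beta_g$. Let $n=\gcd(\bar\beta_0,\dots,\bar\beta_{g-1})$, and let $\mu'$ be the conductor of $\langle\bar\beta_0/n,\dots,\bar\beta_{g-1}/n\rangle$. Then
\[
\tau_{\max}=\mu-(n-1)\mu'-(n-2)\Bigl(\frac{\bar\beta_0}{n}-1\Bigr).
\]
\end{mainthm}

The bound of \cite{AH} is $\tau\le\mu-\frac{3n-2}{4}\mu'$, with equality when $n=2$.

As in \cite{G2}, we follow a well chosen vector field tangent to $S$ along the desingularization. Our first two admissibility conditions are those of \cite{G2,GH2}. The realization of a type by a gluing in the manner of Lins Neto \cite{LN} was used by Genzmer and Hernandes \cite{GH2} to find the smallest Saito number of a class. What we add is a control of the scheme of zeros of the vector field. Its length determines $\tau$, and it can be deformed freely. The proofs do not use the known results on the generic curve.

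\section{Notation}\label{sec:not}

Let $S=\{f=0\}$ be a germ of reduced curve, and set $r(S)=\mu(S)-\tau(S)$. Let
\[
E:(M,D)\to(\C^2,0)
\]
be a composition of $N\ge1$ blowing-ups, centred on the successive strict transforms of $S$, such that the reduced total transform $G$ of $S$ has normal crossings. Until Section \ref{sec:mod}, $E$ need not be minimal. For the inductions, we also allow $S$ to be a finite, possibly empty, disjoint union of such germs; the numerical invariants are then added. Sheaves on $M$ are regarded as germs along $D$.

Let $D_i\subset M$ be the strict transform of the $i$-th exceptional curve and $F_i$ its total transform, so that $F_i\cdot F_j=-\delta_{ij}$. A cycle
\[
A=\sum A_iD_i=\sum a_iF_i
\]
has \emph{coefficients} $A_i$ and \emph{multiplicities} $a_i$. We write $A\ge0$ if all $A_i\ge0$, and $A\succeq0$ if all $a_i\ge0$. The second condition implies the first. A \emph{curvette} of $D_i$ is a smooth germ transverse to $D_i$ at a general point. The cycle $\check D_i$ is defined by $\check D_i\cdot D_j=-\delta_{ij}$. Its multiplicities are those of the image of a curvette of $D_i$, so $\check D_i\succeq 0$.

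We have $H^1(M,\OO)=0$. If $A\ge0$, then $H^0(M,\OO(A))=H^0(M,\OO)$, and Riemann--Roch on $A$ gives
\begin{equation}\label{eq:RR}
h^1(M,\OO(A))=\sum_i\frac{a_i(a_i-1)}2 .
\end{equation}

Let $\Der(S)$ be the module of vector fields tangent to $S$. It is free of rank two, and $X_1,X_2\in\Der(S)$ form a basis if and only if $X_1\wedge X_2$ is a unit times $f\partial_x\wedge\partial_y$ \cite{Sa}. For a reduced curve $H\subset M$, let $T(H)$ be the bundle of vector fields tangent to $H$, and put $T=T(G)$. The divisor of $f\partial_x\wedge\partial_y$, as a section of $\det T$, is
\[
\Theta=\sum m_iF_i,
\]
with $m_i$ as in the introduction. By adjunction, $\Theta\cdot D_i=2-v_i$, where $v_i=(G-D_i)\cdot D_i\geq1$ is the \emph{valence} of $D_i$.

A \emph{family} over a manifold $\Sigma$ is a holomorphic family $(S_t,E_t)$ in which one blows up sections and the pairs $(M_t,G_t)$ are locally trivial. On $\Sigma$, the function $r(t)=r(S_t)$ is lower semicontinuous. The family is \emph{complete} if the Kodaira--Spencer map $T_t\Sigma\to H^1(M_t,T)$ is onto for all $t$. As $D$ is a curve, $H^1$ commutes with base change, so this condition is open in $t$. We shall use the following two standard facts.

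\smallskip
\noindent(F1) Let $\sigma_p:M\to M_p$ be the contraction of $D'=D_{p+1}\cup\dots\cup D_N$. Remove from $G$ some of $D_1,\dots,D_p$, and let $S'$ be the germ at $\sigma_p(D')$ of the image of what remains. It is desingularized by $\sigma_p$. A complete family for $S$ induces a complete family for $S'$. Indeed, the restriction from $D$ to $D'$ is onto on $H^1$, and so is the map obtained by forgetting a non-compact component of the divisor.

\smallskip
\noindent(F2) Let $V$ be a vector bundle on the total space of the $M_t$, over a germ of analytic space. There are arbitrarily large cycles $Y$ with $H^1(V_0(-Y))=0$, and this vanishing persists after any base change. So the sections of $V|_Y$ lift to $V$, and $H^1(V)=H^1(V|_Y)$. By Grauert's theory, $H^0(V|_Y)$ and $H^1(V|_Y)$ are, after any base change, the kernel and the cokernel of a holomorphic $b\times a$ matrix $\Phi(t)$ with $\Phi(0)=0$. Here $b=h^1(V_0)$. All the sections of $V_0$ extend over the subspace $\{\Phi=0\}$.

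\section{Admissible types: a combinatorial remark}\label{sec:comb}

A \emph{type} is a pair $w=(L,P)$, where $L$ is a cycle with integer coefficients and $P$ is a sum of distinct components of $D$. A \emph{block} is a connected component of the curve $D-P$. It is \emph{closed} if it does not meet the strict transform of $S$. Let $\delta(P)$ be the number of double points of $P$. We set
\[
q_i=\begin{cases}-L\cdot D_i+2-v_i&\text{if }D_i\not\subset P,\\ -L\cdot D_i-(P-D_i)\cdot D_i&\text{if }D_i\subset P,\end{cases}
\]
\[
B=\Theta-2L-P=\sum B_iD_i=\sum\beta_iF_i .
\]

\begin{defn}
The type $w$ is \emph{admissible} if
\begin{enumerate}
\item $q_i\ge0$ for all $i$;
\item every closed block contains some $D_i$ with $q_i>0$;
\item $B\ge0$.
\end{enumerate}
It is \emph{extremal} if, moreover, $q_i=1$ for one component of each closed block, said to be \emph{marked}, and $q_i=0$ for all the other components of $D$.
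\end{defn}

There are finitely many admissible types, since (1) gives $L\ge-\sum\check D_i$ and (3) gives $2L\le\Theta$. An extremal type is determined by $P$ and the marked components. For any type we put
\[
\rho(w)=(L+P-\Theta)\cdot L+\delta(P),\qquad h(w)=\sum_i\frac{\beta_i(\beta_i-1)}2,
\]
and for an admissible one
\[
z(w)=\sum_iB_iq_i-\sum_{\Gamma\text{ closed block}}\min\{B_i:\ D_i\subset\Gamma,\ q_i>0\}.
\]
Thus $z(w)\ge0$, with $z(w)=0$ if $w$ is extremal.

\begin{lem}\label{lem:extremal}
If $w$ is admissible and not extremal, there is an extremal type $w_0$ with $\rho(w_0)<\rho(w)-z(w)$.
\end{lem}

\begin{proof}
In each closed block, mark a component which achieves the minimum in $z(w)$. Let $q'_i=q_i-1$ if $D_i$ is marked and $q_i'=q_i$ otherwise. Then $U=\sum q'_i\check D_i$ is effective and non-zero, and $w_0=(L-U,P)$ is extremal. We have $z(w)=-B\cdot U$ and $\rho(w)-\rho(w_0)=-B\cdot U-U^2$. Finally, $U^2<0$.
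\end{proof}

\section{Minimal vector fields}

\subsection{Definition of a minimal vector field}

For a type $w$, consider the bundle
\[
T_w=T(G-P)\otimes\OO(-L-P).
\]
By Hartogs' theorem, $H^0(T_w)\subset\Der(S)$. The restriction $T_w|_{D_i}$ has a natural quotient line bundle $Q_i$. If $D_i\not\subset P$, it is the bundle of vector fields on $D_i$ vanishing on the other components of $G-P$, twisted by $-L-P$. If $D_i\subset P$, it is the normal bundle of $D_i$, with the same twist. In both cases $\deg Q_i=q_i$.

Write $X\in\Der(S)$ as $a_1X_1+a_2X_2$ in a basis. We only consider vector fields for which
\[
\ind(X)=\dim\C\{x,y\}/(a_1,a_2)
\]
is finite. This number is zero if and only if $X$ is part of a basis. The \emph{type of $X$} is $(L,P)$, where $L_i$ is the order along $D_i$ of $X$ as a meromorphic section of $T$, and $P$ is the sum of the components that are dicritical, that is, not invariant by the foliation of $X$.

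At a general point of $D_i=\{u=0\}$, with $x$ a coordinate on $D_i$, the bundle $T_w$ is generated by $u^{L_i+1}\partial_u$ and $u^{L_i+P_i}\partial_x$. These modules form a chain which decreases as $2L_i+P_i$ increases. It follows that $X$ has type $w$ if and only if it is a section of $T_w$ whose image in each $Q_i$ is non-zero. Its zero scheme $Z=Z(X)$ in $T_w$ is then finite, and we denote its length by $|Z|$.

\begin{defn}
A vector field $X$ of type $w$ is \emph{minimal} if it is part of a basis of $\Der(S)$ and $H^0(T_w)=\Der(S)$.
\end{defn}

A general $\C$-linear combination of the elements of a basis is minimal, since it minimizes every $2L_i+P_i$. All the minimal vector fields of $S$ have the same type.

\subsection{Numerical properties of a minimal vector field}

If $X_1,X_2$ is a basis and $X_jf=h_jf$, then $(h_1,h_2)=\bigl((f_x,f_y):f\bigr)$. Hence
\begin{equation}\label{eq:cof}
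r(S)=\dim\C\{x,y\}/(h_1,h_2).
\end{equation}

\begin{lem}\label{lem:chern}
Suppose that the germ $S$ lies in a smooth compact surface. Let $W$ be a rank two bundle on this surface which coincides with $\Der(S)$ near the origin. Let $V$ be the bundle on the blown-up surface equal to $T$ near $D$ and to $W$ elsewhere. Then $c_2(V)=c_2(W)-r(S)$.
\end{lem}

\begin{proof}
By \eqref{eq:cof}, the local section $df/f$ of $W^*$ has a zero of index $r(S)$. As a section of $T^*$ it does not vanish, because its residues along the components of $G$ are positive. Extend it to a $C^\infty$ section of $W^*$ with isolated zeros, and count the zeros in both bundles.
\end{proof}

The next formula is related to G\'omez-Mont's formula for the GSV index \cite{GM}.

\begin{prop}\label{prop:index}
If $X$ has type $w$, then $r(S)=\rho(w)-|Z|+\ind(X)$.
\end{prop}

\begin{proof}
Place the germ in $\mathbb P^2$. By means of a basis of $\Der(S)$, extend $T$, $T(G-P)$ and $T_w$ by the trivial bundle to the blown-up plane. Then $c_1(T)=\Theta$, and $c_2(T)=-r(S)$ by Lemma \ref{lem:chern}. The quotient $T(G-P)/T$ is $\bigoplus_{D_i\subset P}\OO_{D_i}(D_i)$, with total Chern class $\prod(1+D_i)$. Therefore
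\begin{equation}\label{eq:c2}
c_1(T(G-P))=\Theta+P,\qquad c_2(T(G-P))=-r(S)+\Theta\cdot P+\delta(P).
\end{equation}
Twisting gives $c_2(T_w)=\rho(w)-r(S)$. Now extend $X$ to a $C^\infty$ section of the trivial bundle on $\mathbb P^2$. Its zeros away from the origin add up to $-\ind(X)$. Thus $c_2(T_w)=|Z|-\ind(X)$.
\end{proof}

We identify $\det T_w$ with $\OO(B)$ by sending $f\partial_x\wedge\partial_y$ to $1$. The Koszul sequence of $X$ reads
\begin{equation}\label{eq:koszul}
0\longrightarrow\OO\xrightarrow{\ X\ }T_w\xrightarrow{\ X\wedge\ }I_Z(B)\longrightarrow0 .
\end{equation}

\begin{lem}\label{lem:crit}
A vector field $X$ of type $w$ is minimal if and only if $B\ge0$ and $Z$ is a subscheme of $B$. In that case
\[
r(S)=\rho(w)-|Z|,\qquad h^1(T_w)=h(w)+|Z| .
\]
\end{lem}

\begin{proof}
The condition means that $1\in H^0(I_Z(B))$. Since $H^1(\OO)=0$, it holds if and only if $X\wedge X'=1$ for some $X'\in H^0(T_w)$. By Saito's criterion, this is minimality. In that case every section of $\OO(B)$ vanishes on $Z$, so that $h^1(T_w)=h^1(I_Z(B))=h^1(\OO(B))+|Z|$. We conclude with \eqref{eq:RR} and Proposition \ref{prop:index}.
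\end{proof}

\begin{prop}\label{prop:nec}
The type $w$ of a minimal vector field is admissible, and $|Z|\le z(w)$.
\end{prop}

\begin{proof}
Let $\alpha_i$ be the length of $Z\cap D_i$. The image of $X$ in $Q_i$ is non-zero, so $0\le\alpha_i\le q_i$. Filter $\OO_Z$ by the ideals of a chain of divisors going from $0$ to $B$ one component at a time. At each point, the quotient corresponding to the addition of $D_i$ is a cyclic $\OO_{Z\cap D_i}$-module. As $Z\subset B$, we get
\begin{equation}\label{eq:naive}
|Z|\le\sum B_i\alpha_i\le\sum B_iq_i .
\end{equation}
It remains to show that each closed block $\Gamma$ contains a component $D_i$ with $q_i>0$, such that the contribution of $\Gamma$ to the right-hand side can be lowered by $B_i$. This is clear if $\alpha_i<q_i$ for some $D_i\subset\Gamma$. So assume that $\alpha_i=q_i$ on $\Gamma$.

Near $\Gamma$, the bundle $T_w$ is a twist of $T(\Gamma)$. By our assumption, $X|_{D_i}$ spans a line subbundle $\Lambda_i\subset T(\Gamma)|_{D_i}$ which is everywhere complementary to $u\partial_u$, where $D_i=\{u=0\}$. Its annihilator is generated by a section $\eta_i$ of $\Omega^1(\log\Gamma)|_{D_i}$ with residue $1$ along $D_i$. This section defines a logarithmic connection on the normal bundle. As in \cite{CS}, the sum of its residues at the double points of $\Gamma$ on $D_i$ is $-D_i^2$.

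Suppose that $\Lambda_i=\Lambda_j$ at every double point $D_i\cap D_j$ of $\Gamma$. Since $\Gamma$ is a tree, there are non-zero constants $c_i$ with $c_i\eta_i=c_j\eta_j$ at these points. Then $(\sum c_jD_j)\cdot D_i=0$ for all $D_i\subset\Gamma$, which contradicts negative definiteness.

So $\Lambda_i\ne\Lambda_j$ at some double point, where we write $D_i=\{u=0\}$ and $D_j=\{v=0\}$. The section $X$ vanishes there, and thus $q_i,q_j>0$. If $B_i=0$ there is nothing more to prove, so let $B_i\ge1$. Write $X=(g_1,g_2)$ in a frame whose axes at the point are $\Lambda_i$ and $\Lambda_j$. Then $g_2(0,v)=c(v)g_1(0,v)$ with $c(0)=0$, and the order $\alpha$ of $g_2(u,0)$ is the local length of $Z\cap D_j$. The function $(g_2-c(v)g_1)/u$ belongs to $(I_Z:u)$ and has order $\alpha-1$ on $D_j$. In the local filtration, add all the copies of $D_i$ first. The last $B_j$ quotients are killed by $v$ and by $(I_Z:u)$, so each has length at most $\alpha-1$. This lowers \eqref{eq:naive} by $B_j$.
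\end{proof}

\subsection{Existence of minimal vector fields of given type}

Let $\Gamma$ be a connected union of components of $D$, and let $M_\Gamma$ be the germ of $M$ along $\Gamma$. We have $H^1(M_\Gamma,\OO)=0$, so a line bundle on $M_\Gamma$ is determined by its degrees.

\begin{lem}\label{lem:van}
If $G'\supset\Gamma$ is a normal crossings curve in $M_\Gamma$, then $H^1(M_\Gamma,\Omega^1(\log G'))=0$.
\end{lem}

\begin{proof}
Let $\Omega^1_c$ be the sheaf of closed forms. Since $H^1(\OO)=0$, the space $H^1(\Omega^1_c)$ embeds in $H^2(\Gamma,\C)$. It is therefore spanned by the classes of the $D_i\subset\Gamma$, which form a basis of the latter. By the Grauert--Riemenschneider theorem $H^1(\Omega^2)=0$, so these classes span $H^1(\Omega^1)$. They vanish in $H^1(\Omega^1(\log G'))$. The residue sequence shows that this last space is a quotient of $H^1(\Omega^1)$, because the components of $G'$ are rational curves or discs.
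\end{proof}

\begin{prop}\label{prop:exist}
Let $w$ be admissible and let $0\le z\le z(w)$ be an integer. Some curve of $\Top(S)$ has a minimal vector field of type $w$ with $|Z|=z$.
\end{prop}

\begin{proof}
Write $z=\sum_i\sum_{j=1}^{q_i}k_{ij}$ with $0\le k_{ij}\le B_i$ and with at least one $k_{ij}$ equal to zero in each closed block. We build foliated pieces and glue them.

Let $\Gamma$ be a block. For $D_i\subset\Gamma$, choose disjoint curvettes $H_{ij}$, $1\le j\le q_i$. Let $G'$ be the union of $\Gamma$, of the branches of the strict transform of $S$ that meet $\Gamma$, and of the $H_{ij}$ with $k_{ij}=0$. Let $H$ be the union of the other $H_{ij}$. Since $G'\ne\Gamma$, negative definiteness provides an effective divisor with support $G'$ and of degree zero on each $D_i\subset\Gamma$. It is the divisor of a function $g$ on $M_\Gamma$. By Lemma \ref{lem:van}, there is a section $\eta$ of $\Omega^1(\log(G'+H))$ whose residue on each $H_{ij}\subset H$ vanishes to order exactly $k_{ij}$. After adding a general multiple of $dg/g$, its residues on the components of $G'$ are units. In coordinates with $D_i=\{u=0\}$ and $H_{ij}=\{x=0\}$, the foliation $\eta=0$ is generated by a field $a\,u\partial_u+x\partial_x$ with $(a,x)=(u^{k_{ij}},x)$. It leaves $G'$ invariant, and it is regular at the smooth points of $G'+H$.

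Let $D_i\subset P$. In the line bundle of degree $D_i^2$ over $\mathbb P^1$, with base coordinate $x$ and fibre coordinate $u$, take the foliation of
\[
p(x)\,\partial_u+\sum_{j=1}^{q_i}u^{k_{ij}}\frac{p(x)}{x-j}\,\partial_x,\qquad p(x)=\prod_{j=1}^{q_i}(x-j).
\]
It is regular and transverse to the zero section, also at infinity, except at the points $x=j$. There the ideal of its coefficients is $(x-j,u^{k_{ij}})$. Select as many general leaves as there are branches of $S$ attached to $D_i$.

For each edge of the dual graph with an end in $P$, choose general points on the two components. Identify flow boxes at these points in such a way that the two components become transverse. This is possible because at most one of them is a leaf. We obtain a foliated surface around a curve with the same weighted graph as $D$. It contracts to $(\C^2,0)$. The branches of $S$ kept in the blocks and the selected leaves project onto a curve $C\in\Top(S)$.

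A generator $X$ of the contracted foliation belongs to $\Der(C)$. Its dicritical components are those of $P$. By construction its image in the $i$-th quotient bundle has exactly $q_i$ zeros, counted with multiplicity. These numbers determine $L$, so $X$ has type $w$. Its zero scheme is the disjoint union of the schemes $\{x=u^{k_{ij}}=0\}$. It has length $z$ and lies in $B$, so Lemma \ref{lem:crit} applies.
\end{proof}

\section{Deformations of a minimal vector field}

Throughout this section, $(S_t)_{t\in\Sigma}$ is a complete family. Let $\Sigma(w,z)$ be the set of $t$ such that the minimal vector fields of $S_t$ have type $w$ and $|Z|=z$. By Lemma \ref{lem:crit} and Proposition \ref{prop:nec}, these sets form a finite partition of $\Sigma$, and $r=\rho(w)-z$ on $\Sigma(w,z)$.

\subsection{Moving the zeros}

Let $X\in\Der(S_0)$ have type $w$ and zero scheme $Z$, of length $n$. We do not assume that $X$ is minimal. Apply (F2) to $T_w$ with $Y\supset Z$, and consider the germ at $(0,X|_Y)$ of
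\[
\mathfrak F=\{(t,\xi)\in\Sigma\times\C^a:\ \Phi(t)\xi=0\}.
\]
The tautological section lifts to a family $(X_\varphi)_{\varphi\in\mathfrak F}$ of vector fields of type $w$, equal to $X$ at the base point. Trivialize the pairs $(M_t,G_t)$ near the points of $Z$. The zeros of $X_\varphi$ then define a map
\[
\kappa:\mathfrak F\to\Hilb^n(M),
\]
and $Z(X_\varphi)$ is the part of $\kappa(\varphi)$ supported on $D$. Recall that $\Hilb^n(M)$ is smooth of dimension $2n$ \cite{Fo}. The schemes of length $l$ supported at a given point depend on $l-1$ parameters \cite{Br}, so the schemes supported on $D$ form a subset of $\Hilb^n(M)$ of dimension $n$.

\begin{lem}\label{lem:subm}
After replacing $\Sigma$ by some $\Sigma\times\C^k$, the family being constant along $\C^k$, one can choose the trivializations so that $\mathfrak F$ is smooth of dimension $\dim\Sigma+a-b$ and $\kappa$ is a submersion.
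\end{lem}

\begin{proof}
Let $\Gamma$ be a block, and let $G'$ be the germ of $G-P$ along $\Gamma$. At a point of $Z\cap\Gamma$, a general combination of the two components of $X$ defines a curve that contains $Z$ locally. It meets each $D_i$ with multiplicity the local length of $Z\cap D_i$. Adding curvettes, we get a divisor $H$ in $M_\Gamma$, without compact components, which contains $Z\cap M_\Gamma$ and satisfies $H\cdot D_i=q_i$ for $D_i\subset\Gamma$. The divisors $-L-P-H$ and $K_M+G'$ have the same degrees on $\Gamma$. Hence $T_w(-H)\simeq\Omega^1(\log G')$ on $M_\Gamma$. The quotient $I_ZT_w/T_w(-H)$ is supported on $H$, so Lemma \ref{lem:van} gives
\[
H^1(M_\Gamma,I_ZT_w)=0.
\]

On each $D_i\subset P$, take small closed discs around the double points of $G$ and around the zeros of the image of $X$ in $Q_i$. Let $K_0$ be the union of these discs and of the blocks, and let $K_1$ be the closure of $D\setminus K_0$. The set $K_1$ has a basis of Stein neighbourhoods, and so has $K_0$ once the blocks are contracted \cite{Siu}. Therefore $I_ZT_w$ and $T_w$ have no $H^1$ on $K_0$ or on $K_1$.

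Near a circle of $K_0\cap K_1$, choose coordinates with $D_i=\{u=0\}$ and $x$ constant on the leaves. Then $X=u^{L_i+1}e\,\partial_u$, with $e$ a unit. Modulo $\OO X$, we have
\[
[c\,\partial_x,X]=-u^{L_i+1}e\,\frac{\partial c}{\partial u}\,\partial_x .
\]
Integrating in $u$, we see that every section of $T_w$ on $K_0\cap K_1$ can be written
\begin{equation}\label{eq:circle}
[\theta,X]+(g_0-g_1)X,\qquad\theta\in H^0(K_0\cap K_1,T),\quad g_j\in H^0(K_j,\OO).
\end{equation}
Here we used $H^1(M,\OO)=0$ to split the coefficient of $X$.

The class of $[\theta,X]$ in $H^1(T_w)$ is the obstruction to extending $X$ to the first order deformation defined by the cocycle $\theta$. By Mayer--Vietoris and \eqref{eq:circle}, every class has this form. By completeness, $t\mapsto\Phi(t)(X|_Y)$ has rank $b$ at $0$. This proves the assertion on $\mathfrak F$.

The tangent space of $\Hilb^n(M)$ at $Z$ is $H^0(T_w|_Z)$. Any of its elements lifts to a section $\gamma$ of $T_w$ on $K_0$. Write $\gamma$ on the circles as in \eqref{eq:circle}. The fields $X+\epsilon(\gamma-g_0X)$ on $K_0$ and $X-\epsilon g_1X$ on $K_1$ glue on the first order deformation defined by $\theta$. By completeness, they give a tangent vector to $\mathfrak F$. Its image by $d\kappa$ is $(\gamma+[\theta_0,X])|_Z$, where $\theta_0$ is a germ of section of $T$ at $Z$ which compares the two trivializations. Choose $k$ such germs whose brackets with $X$ span all the $[\theta_0,X]|_Z$. Compose the trivializations with their flows, the times being the coordinates of $\C^k$. Then $d\kappa$ is onto.
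\end{proof}

The factor $\C^k$ has no effect on the statements below, and we omit it.

\begin{prop}\label{prop:codim}
If it is not empty, $\Sigma(w,z)$ is a locally closed analytic subset of $\Sigma$ of pure codimension $h(w)+2z$. Along it, the sections of $T_w$ extend locally.
\end{prop}

\begin{proof}
Let $0\in\Sigma(w,z)$, and let $X,X'$ be a basis of $\Der(S_0)$ with $X$ minimal. We have $b=h(w)+z$. By Lemma \ref{lem:crit}, $\Phi$ vanishes on $\Sigma(w,z)$. Conversely, over $\{\Phi=0\}$ the field $X'$ extends as a section of $T_w$ and forms a basis with $X_\varphi$. So $X_\varphi$ is minimal, and the equality $h^1(T_w)=b$ gives $|Z(X_\varphi)|=z$. Thus $\Sigma(w,z)=\{\Phi=0\}$ near $0$.

Let $\mathcal H\subset\Hilb^z(M)$ be the set of subschemes of $B$. It is defined by $z$ equations and has dimension at most $z$, so it has pure codimension $z$. By what precedes and Lemma \ref{lem:crit}, $\kappa^{-1}(\mathcal H)=\Sigma(w,z)\times\C^a$ as germs of sets. By Lemma \ref{lem:subm}, this germ has pure dimension $\dim\Sigma+a-b-z$.
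\end{proof}

\subsection{The general point of a Tjurina stratum}

We say that $t$ is \emph{general in its stratum} if $(w,z)$ is constant near $t$ on the level set of $r$ through $t$. A level set is a finite union of locally closed sets $\Sigma(w,z)$, so such points are dense in it.

\begin{lem}\label{lem:push}
Let $X$ be minimal of type $w$, with $Z=\emptyset$ and $\beta_i\ge0$ for $i>p$. Then $W=\sigma_{p*}T_w$ is the bundle of vector fields tangent to the curve $\sigma_{p*}(G-P)$, twisted by $-\sigma_{p*}(L+P)$, and $X$ is a nowhere vanishing section of $W$.
\end{lem}

\begin{proof}
Let $S'$ be the germ of $\sigma_{p*}(G-P)$ at $\sigma_p(D')$, as in (F1). Divide $X$ by a local equation of $\sigma_{p*}(L+P)$. We get an element of $\Der(S')$ of some type $w'$, with $T_{w'}\simeq T_w$ near $D'$ and with empty zero scheme. Comparing the degrees of the determinants, the cycle $B$ of $w'$ is $\sum_{i>p}\beta_iF_i$, which is effective. By Lemma \ref{lem:crit}, this element is minimal for $S'$. This is the assertion at the points of $\sigma_p(D')$, and elsewhere there is nothing to prove.
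\end{proof}

The next statement plays, on every stratum, the role that the existence of a Saito vector field plays in \cite{G2} on the generic one.

\begin{prop}\label{prop:beta}
If $0\in\Sigma(w,0)$ is general in its stratum, then $B\succeq0$.
\end{prop}

\begin{proof}
Otherwise, let $p$ be the largest index with $\beta_p<0$. Write $h(w)=h^\circ+h'$, where $h^\circ$ collects the terms with $i\le p$. We keep the notation of Lemma \ref{lem:push} and of its proof. Let $\Sigma'$ be the set $\Sigma(w',0)$ of the induced family $(S'_t)$, with its reduced structure. By (F1) and Proposition \ref{prop:codim}, it has pure codimension $h'$, and a basis of $\Der(S'_0)$ extends along it. So the bundles $W_t$ form a vector bundle over $\Sigma'$.

On $M_p$, the curve $D_p$ has self-intersection $-1$. Put $V=W(D_p)$ and $B^\circ=\sigma_{p*}B\geq0$. Then $\det V=\OO(B^\circ+2D_p)$, and $X$ gives an exact sequence
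\[
0\to\OO(D_p)\to V_0\to\OO(B^\circ+D_p)\to0 .
\]
By \eqref{eq:RR},
\[
h^1(V_0)=h^\circ+\beta_p,\qquad h^1(\det V_0)=h^\circ+2\beta_p+1 .
\]
Moreover, $X\wedge{}:H^1(V_0)\to H^1(\det V_0)$ is onto, because $(B^\circ+2D_p)\cdot D_p=-\beta_p-2\ge-1$.

Complete $X$ to a basis $X,X'$ of $\Der(S_0)=H^0(V_0)$, and apply (F2) to $V$. Let $(A,\mathfrak n)$ be the local ring of $\Sigma'$ at $0$. Let $J\subset A$ be generated by the entries of $\Phi\,(X|_Y)$ and $\Phi\,(X'|_Y)$. Over $A/J$, the fields $X$ and $X'$ extend. Hence so do all the sections of $V_0$, and $\Phi\equiv0$ modulo $J$. The obstructions $o,o'\in H^1(V_0)\otimes J/\mathfrak nJ$ to extending $X$ and $X'$ over $A/\mathfrak nJ$ are thus the classes of $\Phi\,(X|_Y)$ and $\Phi\,(X'|_Y)$. By the definition of $J$, the linear map
\[
(o,o'):(J/\mathfrak nJ)^*\to H^1(V_0)^2
\]
is injective.

The obstruction to extending the wedge product of the two extended fields is $o\wedge X'+X\wedge o'$. It vanishes. Indeed, $B^\circ+2D_p$ is effective and exceptional, so that over any base the sections of $\det V$ are just the functions on $(\C^2,0)$ with parameters, and these extend. Consequently
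\[
\dim J/\mathfrak nJ\le2h^1(V_0)-h^1(\det V_0)=h^\circ-1 .
\]
The zero set of $J$ therefore has codimension at most $h(w)-1$ in $\Sigma$.

On this set, $X,X'$ extend to a basis of $\Der(S_t)$ depending holomorphically on $t$. By \eqref{eq:cof}, $r(t)\le r(0)$ there. Hence $r(t)=r(0)$, by lower semicontinuity. But near $0$ the level set of $r$ is $\Sigma(w,0)$, which has pure codimension $h(w)$. This is a contradiction.
\end{proof}

\subsection{Lowering the Tjurina number by one}

\begin{lem}\label{lem:moves}
Let $0\in\Sigma(w,z)$. Suppose either that $z>0$, or that $z=0$, $B\succeq0$ and $\beta_1\ge2$. Then $0$ is a limit of points $t$ with $r(t)=r(0)+1$.
\end{lem}

\begin{proof}
Let $X$ be minimal, and suppose first that $z>0$. The pairs $(Z_1,c)$ with $Z_1\in\Hilb^z(M)$ and $c\in Z_1$ form a space of pure dimension $2z$. For $Z_1$ close to $Z$, the scheme $Z_1$ is a local complete intersection, so $\OO_{Z_1}$ carries a perfect residue pairing. The ideal $(I_{Z_1}:\mathfrak m_c)$ defines a subscheme $Z_1^c$ of length $z-1$. It lies in $B$ if and only if the equation of $B$ is orthogonal to the hyperplane $\mathfrak m_c/I_{Z_1}$. These are $z-1$ equations, and they hold when $Z_1=Z$. Their solutions thus form a set of dimension at least $z+1$ at such a point.

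For a solution with $c\in D$, the scheme $Z_1$ is supported on $D$. These solutions form a set of dimension at most $z$. Hence there are schemes $Z_1^c\sqcup\{c\}$ arbitrarily close to $Z$, with $Z_1^c\subset B$ and $c\notin D$. By Lemma \ref{lem:subm}, they are values $\kappa(\varphi)$ with $\varphi$ close to the base point. By Lemma \ref{lem:crit}, $X_\varphi$ is minimal and $r=\rho(w)-(z-1)$.

In the second case, we work on the connected component of $M$ that contains $D_1$, and keep $X$ unchanged on the others. Apply Lemma \ref{lem:push} with $p=1$. The section $X$ of $W$ does not vanish, and $\det W=\OO(\beta_1D_1)$. Complete $X$ to a basis $X,X'$. Since $X\wedge X'$ vanishes on $D_1$, the restriction $X'|_{D_1}$ is a constant multiple of $X|_{D_1}$. We may thus assume that $X'$ is a section of $W(-D_1)$. Put
\[
X^+=X'+\ell X,
\]
with $\ell$ a general linear form. This field is part of a basis of $\Der(S_0)$.

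As $\beta_1\ge2$, the restriction to $D_1$ of the section $X^+$ of $W(-D_1)$ is $X$ times a general section of $\OO_{D_1}(1)$. Over each point of $D_1$ that is blown up later, $X^+$ therefore restricts to a non-zero constant multiple of $X$. It follows that $X^+$ has type $w^+=(L+F_1,P)$ and vanishes at a single point, which is a general point of $D_1=\{u=0\}$. In a frame starting with $X$, its components there are $x$ and $u^{\beta_1-1}$, for a suitable coordinate $x$. By Proposition \ref{prop:index},
\[
r(0)=\rho(w^+)-(\beta_1-1).
\]
Apply Lemma \ref{lem:subm} to $X^+$ and to the schemes $\{x=u^{\beta_1-2}(u-\epsilon)=0\}$. Their part on $D$ has length $\beta_1-2$. It lies in $B-2F_1\succeq0$, which is the cycle $B$ of $w^+$. By Lemma \ref{lem:crit}, the corresponding curves have $r=\rho(w^+)-(\beta_1-2)$.
\end{proof}

The remaining case is treated by induction. For $\varepsilon\in\{0,1\}$, let $S^\varepsilon$ be the germ of $\sigma_{1*}(G-\varepsilon D_1)$ at $\sigma_1(D_2\cup\dots\cup D_N)$. Set
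\[
\gamma_\varepsilon=\varepsilon(2-v_1)+\Bigl\lfloor\frac{(m_1+\varepsilon)^2}{4}\Bigr\rfloor,\qquad\psi_\varepsilon=r(S^\varepsilon)+\gamma_\varepsilon .
\]

\begin{lem}\label{lem:ineq}
We have $r(S)\le\min(\psi_0,\psi_1)$. Equality holds if a minimal vector field has $Z=\emptyset$, $B\succeq0$ and $\beta_1\le1$.
\end{lem}

\begin{proof}
Let $W^\varepsilon$ be the bundle on $M_1$ of vector fields tangent to $\sigma_{1*}(G-\varepsilon D_1)$. Extend it to the blown-up plane as in Proposition \ref{prop:index}. Then $c_1(W^\varepsilon)=(m_1+\varepsilon)D_1$. By Lemma \ref{lem:chern} applied to $S^\varepsilon$, and by \eqref{eq:c2},
\[
c_2(W^\varepsilon)-r(S^\varepsilon)=-r(S)+\varepsilon(2-v_1).
\]
Let $X$ be an element of the basis used for the extension, and let $k$ be its order along $D_1$ in $W^\varepsilon$. It is a global section of $W^\varepsilon(-kD_1)$ with a finite number $n\ge0$ of zeros. So $n=c_2(W^\varepsilon)+k(m_1+\varepsilon-k)$, and
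\[
r(S)=r(S^\varepsilon)+\varepsilon(2-v_1)+k(m_1+\varepsilon-k)-n\le\psi_\varepsilon .
\]
Under the last hypothesis, take $X$ minimal and $\varepsilon=P_1$. Lemma \ref{lem:push} gives $n=0$, and $m_1+\varepsilon-2k=\beta_1\in\{0,1\}$. Thus $r(S)=\psi_\varepsilon$.
\end{proof}

Define inductively $R(\emptyset)=0$ and $R(S)=\min_\varepsilon\bigl(R(S^\varepsilon)+\gamma_\varepsilon\bigr)$. This integer depends only on the combinatorics of the desingularization, and $r(S)\le R(S)$ by Lemma \ref{lem:ineq}.

\begin{thm}\label{thm:step}
In a complete family, every $t_0$ with $r(t_0)<R(S)$ is a limit of points $t$ with $r(t)=r(t_0)+1$.
\end{thm}

\begin{proof}
We argue by induction on $N$, the case $N=0$ being empty. Put $r_0=r(t_0)$. Suppose that $r$ omits the value $r_0+1$ on an open neighbourhood $U$ of $t_0$. We may assume that $r\ge r_0$ on $U$. Let $U_0=\{t\in U:r(t)=r_0\}$.

At a point of $U_0$ that is general in its stratum, Lemma \ref{lem:moves} gives $z=0$. Then Proposition \ref{prop:beta} gives $B\succeq0$, and Lemma \ref{lem:moves} gives $\beta_1\le1$. By Lemma \ref{lem:ineq},
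\begin{equation}\label{eq:min}
\min(\psi_0,\psi_1)=r_0
\end{equation}
at such a point. These points are dense in $U_0$, and the functions $\psi_\varepsilon\ge r$ are lower semicontinuous. So \eqref{eq:min} holds on the whole of $U_0$.

Choose $\varepsilon$ with $\psi_\varepsilon(t_0)=r_0$. We have $r_0<R(S)\le R(S^\varepsilon)+\gamma_\varepsilon$. By (F1) and the induction hypothesis, there is $t_1\in U$ with $\psi_\varepsilon(t_1)=r_0+1$. Then $r_0\le r(t_1)\le r_0+1$, so $t_1\in U_0$. By \eqref{eq:min}, $\psi_{1-\varepsilon}(t_1)=r_0$.

In the same way, there is $t_2$ arbitrarily close to $t_1$ with $\psi_{1-\varepsilon}(t_2)=r_0+1$, and again $t_2\in U_0$. By semicontinuity, $\psi_\varepsilon(t_2)\ge r_0+1$. This contradicts \eqref{eq:min}.
\end{proof}

\section{Number of moduli with prescribed Tjurina number}\label{sec:mod}

From now on, $S$ is a single singular germ and $E$ is its minimal desingularization, taken to be one blowing-up for a node. For $C\in\Top(S)$, the base $\Sigma_C$ is smooth, the desingularization extends over it, and the Kodaira--Spencer map $T_0\Sigma_C\to H^1(M,T)$ is an isomorphism \cite{Wa,Ma}. In particular, $\Sigma_C$ carries a complete family.

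\begin{proof}[Proof of Theorem \ref{thmA}]
The Milnor number is constant on $\Top(S)$, and $r\le R(S)$ there. Theorem \ref{thm:step} shows that $R(S)$ is the largest value of $r$, and gives (1).

By Lemma \ref{lem:crit} and Propositions \ref{prop:nec} and \ref{prop:exist}, the values of $r$ are exactly the integers $\rho(w)-z$, with $w$ admissible and $0\le z\le z(w)$. Together with Lemma \ref{lem:extremal}, this gives (2).

The flows tangent to $C$ lift to the minimal desingularization, so $H^0(T)=\Der(C)$. The form $df/f$ gives an exact sequence $0\to\OO(\Theta)\to T\to\OO\to0$, and $\Theta\succeq0$. By \eqref{eq:RR} and \eqref{eq:cof}, we recover the classical formula
\[
\dim\Sigma_C=h^1(T)=\sum_i\frac{m_i(m_i-1)}2-r(C).
\]
The level set $\{r=r(C)\}$ is the union of the $\Sigma_C(w,z)$ with $z=\rho(w)-r(C)$. By Proposition \ref{prop:codim}, those which are not empty have pure codimension $h(w)+2\rho(w)-2r(C)$. Only the pairs $(w,z)$ of Proposition \ref{prop:nec} occur. By Proposition \ref{prop:exist}, each of them occurs at the origin of some $\Sigma_C$. This gives (3).
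\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Write $\langle A,A'\rangle=-A\cdot A'=\sum a_ia_i'$. The components of valence $3$ have indices $s_1<\dots<s_g=N$. Those of valence $1$ have indices $1,e_1,\dots,e_g$, with $s_{k-1}<e_k<s_k$ and $s_0=1$. Put $A_k=\check D_{s_k}$ and $C_k=\check D_{e_k}$. Then $A_0=F_1$ and
\[
\Theta=\sum_{k=1}^g(A_k-C_k)-A_0 .
\]
Each centre is infinitely near to the preceding ones, so the proximity relations give $\check D_j\succeq\check D_i$ for $j\ge i$. Up to the index $s_{g-1}$, the multiplicities of $C_g$ are those of $A_{g-1}$, and the multiplicities of $A_g$ are $n$ times as large. Beyond this index, those of $A_{g-1}$ are zero. As $n\ge2$, we get
\begin{equation}\label{eq:dom}
A_g\succeq C_g+A_{g-1}+F_N .
\end{equation}

Consider the type $w^0=(L^0,D_N)$, with $L^0=\sum_{k=1}^{g-1}(A_k-C_k)$. It has $q_1=q_{e_g}=1$, and all its other $q_i$ vanish. Its cycle $B$ is
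\[
(A_g-C_g-A_{g-1}-F_N)+\sum_{k=1}^{g-1}(C_k-A_{k-1})\succeq0 .
\]
So $w^0$ is extremal. Let $\nu'=\bar\beta_0/n$ and $n_k=\gcd(\bar\beta_0,\dots,\bar\beta_{k-1})/\gcd(\bar\beta_0,\dots,\bar\beta_k)$. The usual formulas for the intersection numbers of curvettes and for the conductor \cite{Za} give
\[
\langle A_0,L^0\rangle=\nu'-1,\qquad
\langle A_{g-1},L^0\rangle=\sum_{k=1}^{g-1}(n_k-1)\frac{\bar\beta_k}n=\mu'+\nu'-1 .
\]
Hence
\[
\rho(w^0)=\langle A_g-C_g-A_0,L^0\rangle=(n-1)\mu'+(n-2)(\nu'-1).
\]

It remains to show that the smallest value of $r$ is at least $\rho(w^0)$. Take a curve with this smallest value which is general in its stratum, and let $w=(L,P)$ be its type. By Lemma \ref{lem:extremal} and Proposition \ref{prop:exist}, $w$ is extremal. So $z=0$ and $r=\rho(w)$. By Proposition \ref{prop:beta}, $B\succeq0$. Put $\Delta=L-L^0$, and let $c$ be the number of $k\in\{1,\dots,g-1\}$ with $D_{s_k}\subset P$. We claim that $\Delta\succeq0$ and that the sum of its multiplicities is at least $c$.

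By the definition of the $q_i$, the cycle $\Delta=\sum\langle\Delta,D_i\rangle\check D_i$ is the sum of the following terms.
\begin{itemize}
\item Positive terms: $\check D_j$ for each marked $D_j$; $\bigl((P-D_j)\cdot D_j\bigr)\check D_j$ for $D_j\subset P$; $C_k$ for $1\le k<g$ with $D_{e_k}\subset P$; and $A_g$ if $D_N\not\subset P$.
\item Negative terms: $-A_k$ for $1\le k<g$ with $D_{s_k}\subset P$; $-A_0$ if $D_1\not\subset P$; and $-C_g$ if $D_{e_g}\not\subset P$.
\end{itemize}
For a term $-A_k$ with $k\ge1$, let $D_j$ be the neighbour of $D_{s_k}$ in the direction of $D_N$. All the components on that side of $D_{s_k}$ have index larger than $s_k$. If $D_j\subset P$, pair $-A_k$ with a term $\check D_j$. Otherwise, assign $-A_k$ to the block of $D_j$. Assign $-A_0$ to the block of $D_1$, and $-C_g$ to the block of $D_{e_g}$.

A block has a unique component nearest to $D_1$, so it receives at most one of the terms $-A_0,\dots,-A_{g-1}$. A closed block that receives $-C_g$ lies in the last dead branch, where all the indices are at least $e_g$, and it receives nothing else. So the term received by a closed block is dominated by the term of its marked component. A block that is not closed contains $D_N$, and the terms it receives are dominated by $A_g$, by \eqref{eq:dom}. Each $-A_k$ with $k\ge1$ leaves a non-zero difference. This proves the claim.

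In particular, $\langle B,\Delta\rangle\ge0$ and $\langle\Delta,\Delta\rangle\ge c$. We also have $\langle P,L^0\rangle\le c$. Expanding the definition of $\rho$, we obtain
\[
\rho(w)-\rho(w^0)=\langle B,\Delta\rangle+\langle\Delta,\Delta\rangle-\langle P,L^0\rangle+\delta(P)\ge0 .\qedhere
\]
\end{proof}

\begin{example}
For the semigroup $\langle6,9,19\rangle$, we have $\mu=42$, $n=3$ and $\mu'=2$. Theorem \ref{thmB} gives $\tau_{\max}=37$, while the bound of \cite{AH} gives $\tau\le38$.
\end{example}

\begin{example}
Consider the union of ten smooth curves treated at the end of \cite{G2}. The divisor is a chain $D_1,D_2,D_3$, carrying $4$, $2$ and $4$ branches. We have $\mu=123$, $(m_i)=(8,5,3)$ and $\sum m_i(m_i-1)/2=41$. There are four admissible types, all with $P=D_1+D_3$.
\[
\begin{array}{c|c|c|ccc}
\text{multiplicities of }L&(q_i)&(\beta_i)&\rho(w)&z(w)&h(w)\\\hline
(2,2,0)&(0,0,0)&(3,2,2)&18&0&5\\
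(3,2,0)&(1,0,0)&(1,2,2)&20&1&2\\
(3,3,0)&(0,1,0)&(1,0,2)&21&1&1\\
(3,3,1)&(0,0,1)&(1,0,0)&22&1&0
\end{array}
\]
Theorem \ref{thmA} gives the following Tjurina numbers and numbers of moduli.
\[
\begin{array}{c|ccccc}
k&101&102&103&104&105\\\hline
\mathcal M_k(S)&19&19&19&18&18
\end{array}
\]
The value $\mathcal M_{101}(S)=19$ is the generic number of moduli found in \cite{G2}.
\end{example}

\end{document}
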